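\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\def\eps{\varepsilon}
\def\p{\partial}
\def\dif{{\mathord{{\rm d}}}}
\def\mE{{\mathbb E}}
\def\mR{{\mathbb R}}
\def\mT{{\mathbb T}}
\def\cA{{\mathcal A}}
\def\cC{{\mathcal C}}
\def\cL{{\mathcal L}}
\def\cM{{\mathcal M}}
\def\sF{{\mathscr F}}
\def\sG{{\mathscr G}}
\def\geq{\geqslant}
\def\leq{\leqslant}
\allowdisplaybreaks

\begin{document}

\title[L\'evy noises that regularize differential equations]{A Characterization of the L\'evy Noises that Regularize Differential Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which L\'evy processes $L$ in $\mR^d$ make the equation $\dif X_t=b_t(X_t)\dif t+\dif L_t$ well posed for all bounded continuous drifts. For an ar\-bi\-trary L\'evy process with exponent $\psi$, uniqueness in law holds for all such drifts if and only if $\liminf_{|\xi|\to\infty}{\rm Re}\,\psi(\xi)/|\xi|>0$. For $d\geq2$ and noise that is isotropic up to constants, pathwise uniqueness holds for all such drifts if and only if, in addition, $L$ has a Gaussian part or its L\'evy measure satisfies $\int_{|z|\leq1}|z|^2\log(1/|z|)\nu(\dif z)=\infty$. When ${\rm Re}\,\psi(\xi)/|\xi|\to\infty$, the same test decides strong well-posedness for all bounded measurable drifts. In particular, Veretennikov's theorem holds in every dimension for certain pure jump noises.
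\end{abstract}

\maketitle

\section{Introduction and Main Results}

Let $(L_t)_{t\geq0}$ be a L\'evy process in $\mR^d$ and let $b:\mR_+\times\mR^d\to\mR^d$ be bounded and measurable. We study the SDE
\begin{align}
\dif X_t=b_t(X_t)\dif t+\dif L_t,\qquad X_0=x.\label{SDE}
\end{align}
Without noise, uniqueness can fail even for continuous $b$. This paper asks which L\'evy processes restore uniqueness for \emph{all} drifts, with no H\"older or Sobolev regularity imposed.

Brownian motion does so. By the theorem of Zvonkin \cite{Zv} and Veretennikov \cite{Ve}, every bounded measurable drift then gives a unique strong solution; see \cite{KR} for integrable drifts. For jump noise on the line, Tanaka, Tsuchiya and Watanabe \cite{TTW} proved uniqueness for bounded continuous time-independent drifts under a linear lower bound on the real part of the characteristic exponent. They also gave H\"older counterexamples for $\alpha$-stable noise with $\alpha<1$. Chaudru de Raynal, Menozzi and Priola \cite{CMP} obtained uniqueness in law for continuous drifts and non-degenerate symmetric $1$-stable noise in any dimension.

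In dimension $d\geq2$, the pathwise uniqueness theorems for pure jump noise that we know of require some smoothness of the drift. Priola \cite{Pr} treated $\alpha$-stable noise and H\"older drifts of order $\beta>1-\alpha/2$; see \cite{CSZ,CZZ} for more general noises and \cite{ABM} for the special situation on the line. Zhang \cite{Zh} allowed drifts with $\beta>1-\alpha/2$ derivatives in $L^p$, which include some discontinuous ones, and asked in \cite[Remark 1.2]{Zh} whether bounded measurability is enough. In the opposite direction, Hess-Childs and Rowan \cite{HR} recently constructed drifts for which pathwise uniqueness fails under Brownian and fractional Brownian noise. They list stable noise among their open problems. To our knowledge, no pure jump L\'evy process in dimension $d\geq2$ was known to satisfy Veretennikov's theorem, and no necessary and sufficient condition on the noise was known for either type of uniqueness.

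To state the results, write $\mE e^{i\xi\cdot L_t}=e^{-t\psi(\xi)}$, and let $A$ be the Gaussian covariance matrix and $\nu$ the L\'evy measure of $L$. Put
$$
q(\xi):={\rm Re}\,\psi(\xi)=\tfrac12\xi\cdot A\xi+\int_{\mR^d}(1-\cos\xi\cdot z)\nu(\dif z),\qquad
\kappa:=\liminf_{|\xi|\to\infty}\frac{q(\xi)}{|\xi|}\in[0,\infty],
$$
and
$$
m(r):={\rm tr}A+\int_{\mR^d}(|z|^2\wedge r^2)\nu(\dif z),\qquad r>0.
$$
The function $m(r)$ is non-decreasing, $m(r)/r^2$ is non-increasing, and
\begin{align}
q(\xi)\leq2|\xi|^2m(1/|\xi|).\label{qm}
\end{align}
We use two conditions on $L$.

\smallskip
{\bf (I)}: For some $c_0>0$, $q(\xi)\geq c_0|\xi|^2m(1/|\xi|)$ for all large $|\xi|$.

\smallskip
{\bf (S)}: $\int_0^1m(r)\frac{\dif r}{r}=\infty$. By Fubini's theorem this is equivalent to
$$
A\neq0\quad\mbox{ or }\quad\int_{|z|\leq1}|z|^2\log\frac1{|z|}\,\nu(\dif z)=\infty.
$$

Condition {\bf (I)} says that $q$ is isotropic up to constants. It holds for every rotationally invariant L\'evy process in dimension $d\geq2$, because the average of $1-\cos(t\theta_1)$ over the unit sphere is comparable to $1\wedge t^2$. It also holds for every non-degenerate symmetric stable process, and whenever $A$ is invertible.

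Our first result makes no assumption on the noise.

\begin{theorem}\label{Main1}
Let $L$ be any L\'evy process in $\mR^d$, $d\geq1$. The following are equivalent:
\begin{enumerate}[(i)]
\item $\kappa>0$;
\item for every bounded continuous $b$ and every $x$, SDE \eqref{SDE} has a weak solution, unique in law.
\end{enumerate}
If $\kappa=0$ and $L$ is symmetric, then (ii) fails for a time-independent drift. If $d=1$, one may replace (ii) by strong existence and pathwise uniqueness.
\end{theorem}

\begin{theorem}\label{Main2}
Let $d\geq2$ and assume {\bf (I)}. The following are equivalent:
\begin{enumerate}[(i)]
\item $\kappa>0$ and {\bf (S)} holds;
\item for every bounded continuous $b$ and every $x$, SDE \eqref{SDE} has a pathwise unique strong solution.
\end{enumerate}
The implication (ii)$\Rightarrow$(i) holds without {\bf (I)}.
\end{theorem}

For discontinuous drifts we obtain the following dichotomy.

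\begin{theorem}\label{Main3}
Let $d\geq2$, and assume {\bf (I)} and $\kappa=\infty$. Then SDE \eqref{SDE} has a weak solution, unique in law, for every bounded measurable $b$ and every $x$. Moreover:
\begin{enumerate}[(a)]
\item If {\bf (S)} holds, the solution is always strong and pathwise unique.
\item If {\bf (S)} fails, there is a bounded continuous divergence-free $b$ for which \eqref{SDE} with $x=0$ has no strong solution.
\end{enumerate}
\end{theorem}

\begin{example}\rm
Let $d\geq2$, $A=0$ and
$$
\nu(\dif z)=\frac{1_{|z|\leq1/2}}{|z|^{d+2}(\log\frac1{|z|})^{\gamma}}\dif z,\qquad\gamma>1.
$$
Then $q(\xi)\asymp|\xi|^2(\log|\xi|)^{1-\gamma}$ at infinity. This pure jump noise gives a unique strong solution for every bounded measurable drift if and only if $\gamma\leq2$. Non-degenerate symmetric $\alpha$-stable processes with $\alpha\in(1,2)$ fall under (b), so the question in \cite{Zh} has a negative answer. On the line, a symmetric noise with $q(\xi)\asymp|\xi|/\log|\xi|$ has paths of unbounded variation, yet it fails to regularize some continuous autonomous equation.
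\end{example}

\begin{remark}\rm
Two cases are not decided here. If $d\geq2$ and {\bf (I)} fails, we only prove that $\kappa>0$ and {\bf (S)} are necessary for pathwise uniqueness. If $0<\kappa<\infty$, we treat discontinuous drifts only when they are small compared with $\kappa$. We also point out that the drift in Theorem \ref{Main3}(b) depends on time.
\end{remark}

The reason for {\bf (S)} is the following. At distance $r$, two solutions feel the noise as a Brownian motion of variance $m(r)$. We show that a bounded drift can increase the logarithm of their distance at a rate of order $1/m(r)$, and no faster. Hence the shortest time in which they can separate from distance zero is of order $\int_0m(r)\dif r/r$.

Section 2 proves a resolvent estimate valid for every L\'evy process. It combines the maximal ergodic theorem with a duality argument of the kind used in \cite{DRF}; for related estimates with singular L\'evy measures see \cite{DR}. Section 3 deduces Krylov's estimate and weak well-posedness for small drifts by the perturbation method of \cite{SV}. Section 4 proves Theorem \ref{Main1}. Its counterexample uses repeated homogenization, an idea that goes back to Nadirashvili \cite{Na} and Safonov \cite{Sa} for diffusion coefficients. Section 5 proves the upper bound on the separation rate, using a different Zvonkin transformation on each range of distances. There we use maximal functions as in \cite{Zh} and the logarithmic functional of \cite{CD}, and we absorb part of the noise into the coefficient as in \cite{KP}. Section 6 proves the lower bound and completes the proofs. As in \cite{HR}, the drift there is random and acts on finer and finer scales as $t\downarrow0$.

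Constants $c,C>0$ may change from line to line.

\section{Preliminaries}

A solution of \eqref{SDE} is a c\`adl\`ag adapted process on a filtered space satisfying the usual conditions, on which $L$ is an $(\sF_t)$-L\'evy process. We use the Yamada--Watanabe theorem in the form given in \cite{Ku}: pathwise uniqueness implies uniqueness in law, and together with weak existence it implies strong existence.

We shall sometimes condition on $\sF_\sigma$ for a stopping time $\sigma$. All our assertions concern joint laws of c\`adl\`ag processes and stopping times, so we may work on a Polish space and use regular conditional probabilities. Under these, $L_{\sigma+t}-L_\sigma$ is a L\'evy process with the same exponent, and $\sF_\sigma$-measurable data become deterministic.

Let $\cL$ be the generator of $L$ and $\cA:=\p_t+\cL$. Suppose that
\begin{align}
X_t=x+\int_0^t\beta_s\dif s+L_t,\label{Form}
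\end{align}
with $\beta$ bounded and progressively measurable. For $v\in C_b^\infty(\mR^{1+d})$, It\^o's formula reads
\begin{align}
v(t,X_t)=v(0,x)+\int_0^t(\cA v+\beta_s\cdot\nabla v)(s,X_s)\dif s+M^{v,X}_t,\label{Ito}
\end{align}
where $M^{v,X}$ is a square integrable martingale. Applying It\^o's formula to $|v(t,X_t)|^2$, we get for every bounded stopping time $\sigma$
\begin{align}
\mE|M^{v,X}_\sigma|^2\leq\|v\|_\infty^2+2\mE\int_0^\sigma\big(|v|\,|\cA v+\beta_s\cdot\nabla v|\big)(s,X_s)\dif s.\label{Var}
\end{align}

\begin{lemma}\label{Comp}
Let $b$ be bounded and continuous. Let $b^n$ be uniformly bounded measurable drifts with $\int_0^T\sup_{|y|\leq R}|b^n_t(y)-b_t(y)|\dif t\to0$ for all $T,R$. Let $X^n,Y^n$ solve \eqref{SDE} with drift $b^n$, the same noise, and initial points tending to $x$. Then, along a subsequence, $(X^n-L,Y^n-L,L)$ converges in law to $(X-L,Y-L,L)$, where $X,Y$ are solutions of \eqref{SDE} on a common filtered space.
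\end{lemma}
\begin{proof}
The first two components are uniformly Lipschitz in time, hence tight for locally uniform convergence. Since $L$ has no fixed jump times, the independence of its increments from the past of the triple passes to the limit. Skorokhod's representation and dominated convergence give the equations.
\end{proof}

In particular, weak solutions exist for every bounded continuous $b$.

We write $\|\cdot\|_p$ for the norm of $L^p(\mR^{1+d})$. Let $(\Delta_k)_{k\geq0}$ be the usual Littlewood--Paley decomposition in the variable $x$, with symbols supported in $\cC_0=\{|\xi|\leq2\}$ and $\cC_k=\{2^{k-1}\leq|\xi|\leq2^{k+1}\}$. For $1<p<\infty$, $l=0,1,2$ and any set $J$ of indices (cf. \cite{Gr}),
\begin{align}
\Big\|\Big(\sum_k|\Delta_kg|^2\Big)^{\frac12}\Big\|_p\leq C\|g\|_p,\qquad
\Big\|\nabla^l\sum_{k\in J}\Delta_kg\Big\|_p\leq C\Big\|\Big(\sum_{k\in J}4^{kl}|\Delta_kg|^2\Big)^{\frac12}\Big\|_p.\label{LP}
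\end{align}
Let $\cM$ be the Hardy--Littlewood maximal operator in $x$. If $v\in C_b^1(\mR^d)$ has spectrum in $\{|\xi|\leq2/\eps\}$, then
\begin{align}
\sup_{|z|\leq\eps}|v(x+z)-v(y+z)|\leq C(|x-y|+\eps)\big(\cM|\nabla v|(x)+\cM|\nabla v|(y)\big).\label{Max}
\end{align}
For $z=0$ this is the standard pointwise Sobolev inequality (cf. \cite{CD}). For other $z$, use $\sup_{|z|\leq\eps}|\nabla v(x+z)|\leq C\cM|\nabla v|(x)$, which holds because $\nabla v$ equals its convolution with a fixed Schwartz function dilated to scale $\eps$.

Define the space-time semigroup and its resolvent by
$$
S_sg(t,x):=\mE g(t+s,x+L_s),\qquad Ug:=\int_0^\infty e^{-s}S_sg\,\dif s,
$$
so that $\cA Ug=Ug-g$ for $g\in C_b^\infty(\mR^{1+d})$. Set $\lambda_k:=1+\inf_{\cC_k}q$.

\begin{lemma}\label{Res}
For $2<p<\infty$ there is $C=C(d,p)$ such that, for every L\'evy process and every $g\in L^p(\mR^{1+d})$,
\begin{align}
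\Big\|\Big(\sum_k\lambda_k^2|\Delta_kUg|^2\Big)^{\frac12}\Big\|_p&\leq C\|g\|_p,\label{R1}\\
\|\Delta_kUg\|_\infty&\leq C2^{kd/p}\lambda_k^{-1+1/p}\|g\|_p.\label{R2}
\end{align}
\end{lemma}
\begin{proof}
Write $\lambda_kU=\sum_{j\geq0}T_{j,k}$, where
$$
T_{j,k}:=\lambda_k\int_{j/\lambda_k}^{(j+1)/\lambda_k}e^{-s}S_s\dif s.
$$
On $\cC_k$, the symbol of $e^{-s}S_s$ has modulus at most $e^{-s\lambda_k}$. By Plancherel's theorem, the map $g\mapsto(T_{j,k}\Delta_kg)_k$ has norm at most $Ce^{-j}$ from $L^2$ to $L^2(\ell^2)$.

Each $T_{j,k}$ is convolution with a sub-probability measure, so $|T_{j,k}h|^2\leq T_{j,k}|h|^2$. Hence, for $w\geq0$,
$$
\int\sum_k|T_{j,k}\Delta_kg|^2w\leq(j+1)\int\sum_k|\Delta_kg|^2\,w^\sharp,\qquad w^\sharp:=\sup_{a>0}\frac1a\int_0^aS_s^*w\,\dif s.
$$
The adjoint semigroup $S^*$ is strongly continuous on $L^1$ and contracts $L^1$ and $L^\infty$. The Hopf--Dunford--Schwartz maximal ergodic theorem \cite[Section VIII.7]{DS} therefore gives $\|w^\sharp\|_{p'}\leq C_p\|w\|_{p'}$, where $p'=p/(p-1)$. By duality and \eqref{LP}, the same map has norm at most $C(j+1)^{1/2}$ from $L^{2p}$ to $L^{2p}(\ell^2)$. By interpolation its norm from $L^p$ to $L^p(\ell^2)$ decays exponentially in $j$. Summing over $j$ proves \eqref{R1}.

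For \eqref{R2}, consider the operator $h\mapsto e^{-s}\mE(\Delta_kh)(\cdot+L_s)$ on $\mR^d$. Its norm is at most $Ce^{-s\lambda_k}$ on $L^2$ and at most $C$ on $L^\infty$, hence at most $Ce^{-2s\lambda_k/p}$ on $L^p$. Bernstein's inequality gives
$$
|\Delta_kUg(t,x)|\leq C2^{kd/p}\int_0^\infty e^{-2s\lambda_k/p}\|g(t+s,\cdot)\|_{L^p(\mR^d)}\dif s,
$$
and H\"older's inequality finishes the proof.
\end{proof}

\section{Krylov's estimate and weak solutions for small drifts}

From now on $p_0:=4(d+1)$. Suppose that for some $c_1\in(0,1]$,
\begin{align}
q(\xi)\geq c_1|\xi|,\qquad|\xi|\geq1.\label{Lin}
\end{align}
Then $\lambda_k\geq c_12^{k-1}$. Lemma \ref{Res} and \eqref{LP} give
\begin{align}
\|Ug\|_\infty+\|\nabla Ug\|_p\leq C_1\|g\|_p,\qquad p\in\{p_0/2,p_0\},\label{Grad}
\end{align}
with $C_1=C_1(d,c_1)\geq1$. Put $\delta_1:=1/(2C_1)$.

\begin{theorem}\label{Kry}
Assume \eqref{Lin}, and let $X$ have the form \eqref{Form} with $|\beta|\leq\delta_1$. Then for $p\in\{p_0/2,p_0\}$ and every measurable $g\geq0$,
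\begin{align}
\mu(g):=\mE\int_0^\infty e^{-t}g(t,X_t)\dif t\leq2C_1\|g\|_p.\label{Kry1}
\end{align}
\end{theorem}
\begin{proof}
For $g\in C_b^\infty$, It\^o's formula for $e^{-t}Ug(t,X_t)$ gives
\begin{align}
\mu(g)=Ug(0,x)+\mE\int_0^\infty e^{-t}\beta_t\cdot\nabla Ug(t,X_t)\dif t.\label{Id}
\end{align}
Let $\varrho_n\geq0$ be standard mollifiers on $\mR^{1+d}$, and let $K_n<\infty$ be the supremum of $\mu(g*\varrho_n)$ over $g\geq0$ with $\|g\|_p\leq1$. Apply \eqref{Id} to $g*\varrho_n$. Since $|\nabla U(g*\varrho_n)|\leq|\nabla Ug|*\varrho_n$, \eqref{Grad} yields $K_n\leq C_1+\delta_1C_1K_n$, that is, $K_n\leq2C_1$. Letting $n\to\infty$ proves \eqref{Kry1} for continuous $g$ with compact support. Thus the finite measure $\mu$ has a density in $L^{p'}$ of norm at most $2C_1$.
\end{proof}

\begin{theorem}\label{Weak}
There is $\delta_0=\delta_0(d)>0$ with the following property. If $b$ is measurable and $\|b\|_\infty<\delta_0\kappa$, then for every starting time and point SDE \eqref{SDE} has a weak solution, unique in law.
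\end{theorem}
\begin{proof}
Let $\delta_0$ be the value of $\delta_1$ for $c_1=1$. Choose $0<\kappa'<\kappa$ with $\|b\|_\infty\leq\delta_0\kappa'$, and $R$ such that $q(\xi)\geq\kappa'|\xi|$ for $|\xi|\geq R$. Replacing $X_t$ by $RX_{t/(\kappa'R)}$, we may assume \eqref{Lin} with $c_1=1$, and $\|b\|_\infty\leq\delta_1$.

For any solution, \eqref{Id} says that
$$
\mu(g-b\cdot\nabla Ug)=Ug(0,x).
$$
By \eqref{Grad} and \eqref{Kry1}, this extends to all $g\in L^{p_0}$. The operator $I-b\cdot\nabla U$ is invertible on $L^{p_0}$, so $\mu$ does not depend on the solution. By right continuity the one-dimensional distributions are determined. This holds for every starting time and point, so conditioning at successive times determines the law.

For existence we argue as in \cite[Section 4]{Zh}. Let $b^n\to b$ be mollifications and $X^n$ the corresponding solutions. As in Lemma \ref{Comp}, we may assume that $(X^n-L^n,L^n)\to(X-L,L)$ almost surely, where $L^n$ has the law of $L$ and $X$ has the form \eqref{Form} with $|\beta|\leq\delta_1$. Let $Q=[0,T]\times\{|y|\leq R\}$. Theorem \ref{Kry} applies to $X$ and to each $X^n$, so
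\begin{align*}
\mE\int_0^T|b^n_t(X^n_t)-b_t(X_t)|\dif t&\leq C_T\|(b^n-b^l)1_Q\|_{p_0}+C_T\|(b^l-b)1_Q\|_{p_0}\\
&\quad+\mE\int_0^T|b^l_t(X^n_t)-b^l_t(X_t)|\dif t+o_R(1),
\end{align*}
where $o_R(1)\to0$ as $R\to\infty$, uniformly in $n,l$. Let $n$, $l$ and $R$ tend to infinity in this order.
\end{proof}

\section{Proof of Theorem \ref{Main1}}

The necessity of $\kappa>0$ rests on a homogenization lemma. Suppose that $\kappa=0$. Choose $\xi_j$ and a unit vector $\theta$ with
$$
|\xi_j|\to\infty,\qquad q(\xi_j)/|\xi_j|\to0,\qquad\xi_j/|\xi_j|\to\theta.
$$
Put $\zeta_j:=({\rm Im}\,\psi(\xi_j),\xi_j)\in\mR^{1+d}$, $z=(t,x)$ and $\mT=\mR/2\pi\mathbb Z$. For a bounded smooth scalar function $a$ on $\mR^{1+d}$, let $X^a$ solve \eqref{SDE} with drift $a\theta$ and $x=0$, and set
$$
F(a):=\mE\,\theta\cdot(X^a_1-L_1)=\mE\int_0^1a(t,X^a_t)\dif t.
$$

\begin{lemma}\label{Hom}
Let $H$ be bounded, smooth and strictly positive on $\mR^{1+d}\times\mT$. Put
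$$
H_j(z):=H(z,\zeta_j\cdot z),\qquad\bar H(z):=\Big(\frac1{2\pi}\int_\mT\frac{\dif y}{H(z,y)}\Big)^{-1}.
$$
Then $F(H_j)\to F(\bar H)$.
\end{lemma}
\begin{proof}
We have $\cA e^{i\zeta\cdot z}=-\Psi(\zeta)e^{i\zeta\cdot z}$, where $\Psi(\omega,\xi)=\psi(\xi)-i\omega$ is the exponent of the L\'evy process $(t,L_t)$. Note that $\Psi(\zeta_j)=q(\xi_j)$. As for any L\'evy exponent, $\sqrt{|\Psi|}$ is even and subadditive (cf. \cite[\S7]{BF}). Hence
$$
|\Psi(k\zeta_j+\zeta)|\leq2k^2q(\xi_j)+C(1+|\zeta|^2),\qquad k\in\mathbb Z,\ \zeta\in\mR^{1+d}.
$$
By Fourier expansion, for each $W\in C_c^\infty(\mR^{1+d}\times\mT)$ the functions $w_j(z):=|\xi_j|^{-1}W(z,\zeta_j\cdot z)$ satisfy
\begin{align}
\|w_j\|_\infty+\|\cA w_j\|_\infty\leq C_W\frac{1+q(\xi_j)}{|\xi_j|}\to0.\label{Cor}
\end{align}

Fix $R$ and let $\sigma:=1\wedge\inf\{t:|L_t|\geq R\}$. Before time $\sigma$, the space-time paths of $X^j:=X^{H_j}$ and $X^{\bar H}$ stay in a fixed compact set $Q$. The function $\bar H/H-1$ has mean zero in $y$, so we can choose $W$ with $\p_yW=\bar H/H-1$ on $Q\times\mT$. Then
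$$
H_j\,\theta\cdot\nabla w_j=\bar H-H_j+o(1)\quad\mbox{uniformly on }Q.
$$
By \eqref{Var} and \eqref{Cor}, $\mE|M^{w_j,X^j}_\sigma|^2\to0$. So \eqref{Ito} and Doob's inequality show that
$$
\sup_{t\leq\sigma}\Big|\int_0^t(\bar H-H_j)(s,X^j_s)\dif s\Big|\to0\quad\mbox{in probability}.
$$
Since $\bar H$ is locally Lipschitz, Gronwall's inequality gives $\sup_{t\leq\sigma}|X^j_t-X^{\bar H}_t|\to0$ in probability. Finally, $P(\sigma<1)\to0$ as $R\to\infty$, and $X^j_1-X^{\bar H}_1$ is uniformly bounded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main1}]
(i)$\Rightarrow$(ii). Existence follows from Lemma \ref{Comp}. Weak solutions are the same as solutions of the martingale problem for $\cA+b\cdot\nabla$. Indeed, for a solution of the latter, $N_t:=X_t-x-\int_0^tb_s(X_s)\dif s$ makes each $e^{i\xi\cdot N_t+t\psi(\xi)}$ a martingale.

Every point of $\mR_+\times\mR^d$ has a neighbourhood on which $b$ agrees with $v+\tilde b$, where $v$ is a constant vector, $\tilde b$ is continuous and $\|\tilde b\|_\infty<\delta_0\kappa$. Adding $vt$ to $L_t$ does not change $q$. So the martingale problem with drift $v+\tilde b$ is well posed by Theorem \ref{Weak}. By the localization principle \cite[Theorems 4.6.1 and 4.6.2]{EK}, a martingale problem that agrees near each point with a well-posed one has at most one solution.

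(ii)$\Rightarrow$(i). Let $\kappa=0$ and $\eps_n:=2^{1-n}$. We construct bounded smooth functions $0<a_n^-\leq a_n^+$ such that
\begin{align}
a_n^+\leq\eps_n\ \mbox{ on }\{a_n^-\neq a_n^+\},\qquad\|a_{n+1}^+-a_n^+\|_\infty\leq2\eps_n,\qquad|F(a_{n+1}^\pm)-F(a_n^\pm)|\leq2^{-n-3}.\label{Ind}
\end{align}
Start with $a_0^-=1$ and $a_0^+=2$. Fix smooth functions $\rho_1,\rho_2\geq0$ on $\mT$, each of mean one, with $\rho_1\geq3$ on the support of $\rho_2$. Fix a smooth $\chi:\mR\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Given $a_n^\pm$, put $\chi_n:=\chi(a_n^+/\eps_n)$ and define $H^\pm$ by
\begin{align*}
\frac1{H^+(z,y)}&=\frac{1+\frac12\chi_n(z)(\rho_1(y)-1)}{a_n^+(z)},\\
\frac1{H^-(z,y)}&=\frac1{H^+(z,y)}+\Big(\frac1{a_n^-(z)}-\frac1{a_n^+(z)}\Big)\rho_2(y).
\end{align*}
Then $\bar H^\pm=a_n^\pm$ and $0<H^-\leq H^+\leq2a_n^+$. We have $H^+=a_n^+$ unless $a_n^+\leq2\eps_n$, so $|H^+-a_n^+|\leq2\eps_n$ everywhere. Where $H^-\neq H^+$, we have $a_n^+\leq\eps_n$, $\chi_n=1$ and $\rho_1\geq3$, so $H^+\leq\eps_{n+1}$. By Lemma \ref{Hom}, we may take $a_{n+1}^\pm:=H_j^\pm$ with $j$ large.

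By \eqref{Ind}, both sequences $a_n^\pm$ converge uniformly to the same bounded continuous function $a$. On the other hand, $F(a_0^+)-F(a_0^-)=1$, so $F(a_n^+)-F(a_n^-)\geq\frac12$ for all $n$. Lemma \ref{Comp} produces two solutions $X^\pm$ of \eqref{SDE} with drift $a\theta$ and $x=0$ such that
$$
\mE\int_0^1a(t,X_t^+)\dif t-\mE\int_0^1a(t,X_t^-)\dif t\geq\tfrac12.
$$
Their laws differ. If $L$ is symmetric, then ${\rm Im}\,\psi=0$, and none of the functions above depends on $t$.

Finally, let $d=1$ and let $X,Y$ be solutions with the same noise and initial point. Since $X-Y$ is Lipschitz in time, $X\vee Y=Y+(X-Y)^+$ is also a solution. Under uniqueness in law it has the same law as $X$ and as $Y$, which forces $X=Y$. The Yamada--Watanabe theorem gives the last assertion.
\end{proof}

\section{The separation of two solutions}

We first consider a noise that behaves like a Brownian motion of unit variance at all scales above $\eps$. The constants in the next lemma do not depend on $\eps$.

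\begin{lemma}\label{Key}
Given $c_1\in(0,1]$, there are $\delta,C>0$ depending only on $d,c_1$ with the following property. Let $\eps\in(0,1]$, and let $L$ be a centered L\'evy process with jumps bounded by $\eps$ that satisfies \eqref{Lin} and
\begin{align}
\mE|L_1|^2\leq2,\qquad q(\xi)\geq c_1\min(|\xi|^2,\eps^{-2})\quad\mbox{for all }\xi.\label{Quad}
\end{align}
Let $\|b\|_\infty\leq\delta$, and let $X,Y$ solve \eqref{SDE} up to a bounded stopping time $\sigma$, with arbitrary initial points. Then $D:=X-Y$ satisfies
\begin{align}
\mE\log\frac{\eps^2+|D_\sigma|^2}{\eps^2+|D_0|^2}\leq C(1+\mE\sigma).\label{Log}
\end{align}
\end{lemma}
\begin{proof}
Take $\delta\leq\delta_1\leq\frac12$, to be decreased below. Continue $X,Y$ after $\sigma$ with zero drift, so that Theorem \ref{Kry} applies to both. Write $\ell(h):=\log(\eps^2+|h|^2)$ and $p=p_0$.

{\bf (Step 1: reduction to one block.)} Let $\tau:=1\wedge\inf\{t:|L_t|\geq2\}$. By Kolmogorov's maximal inequality, $\mE\tau\geq\frac12$. It suffices to prove that
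\begin{align}
\mE\big[\ell(D_{\sigma\wedge\tau})-\ell(D_0)\big]\leq C.\label{Block}
\end{align}
Indeed, let $0=\tau_0<\tau_1<\cdots$ be the successive iterates of $\tau$. Conditioning on $\sF_{\tau_i}$ and applying \eqref{Block}, we bound the left side of \eqref{Log} by $C\sum_iP(\tau_i<\sigma)$. The summation is legitimate because $\ell(D_t)$ is Lipschitz in $t$. Moreover,
$$
\mE\tau\sum_iP(\tau_i<\sigma)=\mE\sum_i1_{\tau_i<\sigma}(\tau_{i+1}-\tau_i)\leq\mE\sigma+1.
$$

If $|D_0|\geq1$, then $|D_t|\leq2|D_0|$ for $t\leq1$, and \eqref{Block} is clear. So, after a translation, assume $X_0=0$ and $|Y_0|<1$. Then $|X_t|,|Y_t|\leq4$ for $t<\tau$, and we may replace $b$ by its restriction to $[0,1]\times\{|x|\leq4\}$, extended by zero. Thus $\|b\|_p\leq C\delta$.

{\bf (Step 2: the transformation.)} By \eqref{Grad}, the equation $f=b+b\cdot\nabla Uf$, read componentwise, has a solution with $\|f\|_p\leq C\delta$. Approximating it, we find $f\in C_c^\infty(\mR^{1+d};\mR^d)$ such that $u:=Uf$ satisfies
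$$
\|f\|_p\leq C\delta,\qquad e:=b+b\cdot\nabla u-f,\qquad\|e\|_p\leq\eps.
$$
Split $u=u'+u''$, where $u':=\sum_{2^k\leq1/\eps}\Delta_ku$.

For $2^k\leq1/\eps$ we have $\lambda_k\geq c4^k$. By Lemma \ref{Res}, \eqref{LP} and Bernstein's inequality,
\begin{align}
\|\nabla^2u'\|_p\leq C\delta,\qquad\|\nabla u'\|_\infty\leq C\delta\sum_k2^{k(\frac{d+2}p-1)}\leq C\delta.\label{Low}
\end{align}
For $2^k>1/\eps$ we have $\lambda_k\geq c\max(\eps^{-2},2^k)$, and so $\lambda_k^{-1+1/p}\leq C\eps2^{k(\frac1p-\frac12)}$. Since $(d+1)/p=\frac14$, the same tools give
\begin{align}
\|u''\|_\infty\leq C\delta\eps,\qquad\|u''\|_p\leq C\delta\eps^2,\qquad\|\nabla u''\|_p+\|\cA u''\|_p\leq C\delta.\label{High}
\end{align}
For the last term we used that $\cA u''$ is the high frequency part of $u-f$. We now fix $\delta$ so small that
\begin{align}
|u(t,x)-u(t,y)|\leq\tfrac14(|x-y|+\eps).\label{Lip}
\end{align}
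Then $Z_t:=D_t+u(t,X_t)-u(t,Y_t)$ satisfies
\begin{align}
\tfrac34(\eps+|D_t|)\leq\eps+|Z_t|\leq\tfrac54(\eps+|D_t|).\label{Equiv}
\end{align}
So it is enough to prove \eqref{Block} for $Z$.

{\bf (Step 3: the estimate.)} Since $b+\cA u+b\cdot\nabla u=u+e$, up to time $\sigma\wedge\tau$ we have
$$
\dif Z_t=\big[(u+e)(t,X_t)-(u+e)(t,Y_t)\big]\dif t+\dif M_t,
$$
where $M=M'+M^{u'',X}-M^{u'',Y}$ and $M':=M^{u',X}-M^{u',Y}$. Write $\langle M\rangle$ for the trace of the predictable quadratic variation. Apply It\^o's formula to $\eps^2+|Z_t|^2$ and use the concavity of the logarithm. With \eqref{Lip} and \eqref{Equiv}, this gives
\begin{align}
\mE\big[\ell(Z_{\sigma\wedge\tau})-\ell(Z_0)\big]\leq C+\frac1\eps\mE\int_0^1\big(|e|(t,X_t)+|e|(t,Y_t)\big)\dif t+C\mE\int_0^{\sigma\wedge\tau}\frac{\dif\langle M\rangle_t}{\eps^2+|D_t|^2}.\label{Three}
\end{align}
The second term is at most $C$ by Theorem \ref{Kry}.

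All jumps of $L$ have size at most $\eps$, and ${\rm tr}A+\int|z|^2\nu(\dif z)\leq2$. Hence, with $G:=\cM|\nabla^2u'|$, \eqref{Max} yields
\begin{align*}
\frac{\dif\langle M'\rangle_t}{\dif t}&\leq2\sup_{|z|\leq\eps}|\nabla u'(t,X_t+z)-\nabla u'(t,Y_t+z)|^2\\
&\leq C(\eps^2+|D_t|^2)\big(G^2(t,X_t)+G^2(t,Y_t)\big).
\end{align*}
By Theorem \ref{Kry} with exponent $p/2$, the maximal theorem and \eqref{Low}, the contribution of $M'$ to \eqref{Three} is at most $C\|G\|_p^2\leq C$. Finally, \eqref{Var}, Theorem \ref{Kry} with exponent $p/2$, and \eqref{High} give
$$
\mE\langle M^{u'',X}\rangle_1\leq\|u''\|_\infty^2+C\|u''\|_p\big(\|\cA u''\|_p+\|\nabla u''\|_p\big)\leq C\eps^2,
$$
and likewise for $Y$. So these two martingales also contribute at most $C$.
\end{proof}

We now apply Lemma \ref{Key} on each range of distances where $m$ is nearly constant.

\begin{theorem}\label{Stab}
Assume {\bf (I)}. There is $\delta=\delta(d,c_0)>0$ such that, for every measurable $b$ with $\|b\|_\infty<\delta\kappa$, there are $r_0,C>0$ with the following property. Let $X,Y$ solve \eqref{SDE} up to a stopping time $\tau$, with the same noise and initial points $x,y$. Then for $T>0$ and $|x-y|<\eta\leq r_0$,
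\begin{align}
P\Big(\sup_{t\leq T\wedge\tau}|X_t-Y_t|\geq\eta\Big)\leq C(1+T)\Big(\int_{|x-y|}^\eta m(r)\frac{\dif r}r\Big)^{-1}.\label{Stab1}
\end{align}
In particular, if {\bf (S)} holds and $x=y$, then $X=Y$ up to time $\tau$.
\end{theorem}
\begin{proof}
Fix $K\geq2$ with $c_0K^2\geq8$, and let $\delta$ be given by Lemma \ref{Key} with $c_1=K^{-2}$. Dividing $X,Y,L$ by a suitable $\kappa'<\kappa$ does not change $c_0$. So we may assume that $\|b\|_\infty\leq\delta$ and that, for some $r_0$,
\begin{align}
q(\xi)\geq\max\big(|\xi|,\,c_0|\xi|^2m(1/|\xi|)\big),\qquad|\xi|\geq1/r_0.\label{Norm}
\end{align}
By \eqref{qm}, $m(r)\geq r/2$ for $r\leq r_0$. Let $D=X-Y$, which is continuous, and let $P_\eta$ be the probability in \eqref{Stab1}. Define
$$
T_r:=\inf\{t:|D_t|\geq r\}\wedge T\wedge\tau,\qquad I_j:=\{r\in(|x-y|,\eta]:2^{-j}\leq m(r)<2^{1-j}\}.
$$
The sets $I_j$, $j\in\mathbb Z$, are disjoint intervals, and are empty unless $2^{-j}\leq m(r_0)$.

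{\bf (Claim:)} If $r<r'$ belong to $I_j$, then
\begin{align}
P_\eta\,2^{-j}\log(r'/r)\leq C2^{-j}+C\mE(T_{r'}-T_r).\label{Window}
\end{align}

We may suppose that $r'\geq4Kr$. Put $h:=m(r)$ and $\rho:=Kr$. Then $m(\rho)\leq2h$ and $h\geq m(r')/2\geq r'/4\geq\rho$. Write $L=L^1+L^2$, where $L^1$ is the sum of the Gaussian part and the compensated jumps of size at most $\rho$. Then $\mE|L^1_1|^2\leq m(\rho)\leq2h$. The real part $q^1$ of the exponent of $L^1$ satisfies
$$
q^1\geq q-2\nu(|z|>\rho)\geq q-4h/\rho^2.
$$
For $|\xi|\geq1/r$, \eqref{Norm} gives $q(\xi)\geq c_0h/r^2\geq8h/\rho^2$. Hence
$$
q^1(\xi)\geq q(\xi)/2\geq\max(|\xi|/2,\,4h/\rho^2),\qquad|\xi|\geq1/r.
$$
For $0<|\xi|\leq1/r$, choose an integer $n$ with $1/r\leq n|\xi|\leq2/r$. Since $1-\cos nt\leq n^2(1-\cos t)$,
$$
q^1(\xi)\geq n^{-2}q^1(n\xi)\geq h|\xi|^2/K^2.
$$
It follows that $h^{-1}L^1_{ht}$ satisfies the assumptions of Lemma \ref{Key} with $c_1=K^{-2}$ and $\eps=\rho/h\leq1$.

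The processes $L^1,L^2$ are independent, and their increments after time $t$ are jointly independent of $\sF_t$. Therefore $L^1$ is a L\'evy process for the filtration $\sG_t:=\sF_t\vee\sigma(L^2_s,s\geq0)$. The processes $X-L^2$ and $Y-L^2$ have difference $D$, and they solve the equation with noise $L^1$ and drift $b_t(\cdot+L^2_t)$. Condition on $\sG_{T_\rho}$, and divide both time and space by $h$. This leaves the supremum of the drift unchanged, so Lemma \ref{Key} gives
$$
\mE\log\frac{\rho^2+|D_{T_{r'}}|^2}{\rho^2+|D_{T_\rho}|^2}\leq C+\frac Ch\,\mE(T_{r'}-T_\rho).
$$
Since $|D_{T_\rho}|\leq\rho$, the left side is at least $2P_\eta\log(r'/\rho)-\log2$. Multiplying by $h$ and using $T_\rho\geq T_r$ proves the claim.

Now choose $r_j<r_j'$ in $I_j$ for finitely many $j$. The time intervals $(T_{r_j},T_{r'_j})$ are disjoint subsets of $[0,T]$. Summing \eqref{Window} gives
$$
P_\eta\sum_j2^{-j}\log(r_j'/r_j)\leq C(1+T).
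$$
The supremum of the sum over all such choices is $\sum_j2^{-j}\int_{I_j}\dif r/r\geq\frac12\int_{|x-y|}^\eta m(r)\dif r/r$.
\end{proof}

\section{Proofs of Theorems \ref{Main2} and \ref{Main3}}

It remains to show that the rate $1/m(r)$ can be attained. Neither {\bf (I)} nor $\kappa>0$ is needed for this.

\begin{theorem}\label{Counter}
Let $d\geq2$, and let $L$ be any L\'evy process for which {\bf (S)} fails. Then there are a bounded continuous divergence-free drift $b$, smooth for $t>0$, a time $T>0$, and two solutions $X,Y$ of \eqref{SDE} with $x=0$ and the same noise, such that $X_T\neq Y_T$ almost surely.
\end{theorem}
\begin{proof}
{\bf (Step 1: a random drift.)} Put $r_n:=2^{-n}$ and $m_n:=m(r_n)+r_n^{1/2}$. Since {\bf (S)} fails, $\sum_nm_n<\infty$. Choose $a_n\in(0,1]$ with $a_n\to0$ and $\sum_nm_n/a_n^2<\infty$. Set
$$
h_n:=\frac{r_n^2}{100m_n},\qquad\eta_n:=\frac{a_nh_n}{r_n}\leq\frac{r_n^{1/2}}{100},\qquad N_n:=\lceil200\eta_n^{-2}\rceil.
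$$
Then $N_nh_n\leq Cm_n/a_n^2$, so the times $t_n:=\sum_{k\geq n}N_kh_k$ are finite and decrease to $0$. Let $n_0$ be large, to be fixed in Step 2, and let $T:=t_{n_0}$.

For $n\geq n_0$, divide $[t_{n+1},t_n]$ into $N_n$ steps of length $h_n$. To each step attach a phase $\phi$, uniform on $\mT$, and a vector $\theta$, uniform on the unit circle of the $(x_1,x_2)$-plane. All these variables are independent of each other and of $L$. Let $\theta^\perp$ be the rotation of $\theta$ by $\pi/2$ in that plane, and put $\xi:=\theta/r_n$ and $\omega:={\rm Im}\,\psi(\xi)$. Fix $\chi\in C_c^\infty(0,1)$ with $0\leq\chi\leq1$ and $\int\chi\geq0.99$. On the step $[s,s+h_n]$ define
$$
b_t(x):=a_n\chi\Big(\frac{t-s}{h_n}\Big)\cos\big(\xi\cdot x+\omega(t-s)+\phi\big)\,\theta^\perp.
$$
Set $b_t=0$ for $t=0$ and for $t\geq T$. Every realization of $b$ is bounded, divergence-free, and smooth for $t>0$. It is continuous at $t=0$ because $a_n\to0$.

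{\bf (Step 2: one step.)} We drop the index $n$. Let $X,Y$ follow the equation on $[s,s+h]$, and suppose that $D:=X_s-Y_s$ is a non-zero vector of the $(x_1,x_2)$-plane. Expectations in this step are conditional on the past before time $s$. Since $\xi\cdot\theta^\perp=0$, the drift does not affect $\xi\cdot X_t$ or $\xi\cdot Y_t$. So the difference at time $s+h$ is exactly $D'=D+\Theta\theta^\perp$, where
\begin{align*}
\Theta&:=ah\,{\rm Re}\Big[e^{i\phi}J\big(e^{i\xi\cdot X_s}-e^{i\xi\cdot Y_s}\big)\Big],\\
J&:=\frac1h\int_0^h\chi(v/h)e^{i\xi\cdot(L_{s+v}-L_s)+i\omega v}\dif v.
\end{align*}
We have $|J|\leq1$. By \eqref{qm}, $hq(\xi)\leq0.02$, and so
$$
\mE(|J|^2\,|\,\theta)\geq|\mE(J\,|\,\theta)|^2\geq(0.99e^{-0.02})^2\geq0.94.
$$
Thus $|\Theta|\leq\eta|D|$, and averaging over $\phi$ gives
$$
\mE(\Theta\,|\,\theta)=0,\qquad\mE(\Theta^2\,|\,\theta)=\tfrac12\eta^2(\theta\cdot D)^2w,\qquad w:=\mE(|J|^2\,|\,\theta)\frac{\sin^2(\xi\cdot D/2)}{(\xi\cdot D/2)^2}.
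$$
Here $0\leq w\leq1$, and $w\geq0.85$ if $|D|\leq r$. Let $\vartheta$ be the angle between $\theta$ and $D$. Taylor's formula yields
$$
\mE\frac1{|D'|}=\frac1{|D|}\Big(1+\frac{\eta^2}4\mE\big[w\cos^2\vartheta\,(3\sin^2\vartheta-1)\big]+O(\eta^3)\Big),
$$
with an absolute constant in the remainder. If $|D|\leq r$, the expectation on the right is at most $\frac38-\frac{0.85}2=-\frac1{20}$. If $|D|>r$, it is at most $\frac38$, and $r/|D|<1$. Hence, if $n_0$ is large enough, in both cases
\begin{align}
\mE\frac r{|D'|}\leq\Big(1-\frac{\eta^2}{100}\Big)\frac r{|D|}+C\eta^2.\label{Step}
\end{align}

{\bf (Step 3: iteration.)} For $k>n_0$, let $X^k,Y^k$ solve \eqref{SDE} with drift $b1_{t\geq t_k}$, starting from $0$ and $r_ke_1$. For $n_0\leq n\leq k$, put
$$
y_n:=\mE\frac{r_n}{|X^k_{t_n}-Y^k_{t_n}|},
$$
where the expectation is over both $b$ and $L$. Then $y_k=1$. Apply \eqref{Step} on each of the $N_n$ steps of $[t_{n+1},t_n]$. Since $r_n=2r_{n+1}$,
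$$
y_n\leq2e^{-2}y_{n+1}+100C\leq\tfrac12y_{n+1}+100C.
$$
Therefore $\mE|X^k_T-Y^k_T|^{-1}$ is bounded uniformly in $k$. By Fatou's lemma, there is a realization of $b$ for which the expectation over $L$ alone stays bounded along a subsequence. Fix this $b$. Along a further subsequence, Lemma \ref{Comp} gives two solutions $X,Y$ starting from $0$ with the same noise. By lower semicontinuity, $\mE|X_T-Y_T|^{-1}<\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main2}]
Assume (ii). Then uniqueness in law holds for every bounded continuous drift, so $\kappa>0$ by Theorem \ref{Main1}. Condition {\bf (S)} holds by Theorem \ref{Counter}. This argument does not use {\bf (I)}.

Assume (i), and let $X,Y$ be two solutions with the same noise and initial point. Suppose that $\sigma:=\inf\{t:X_t\neq Y_t\}$ is finite with positive probability. Since $X-Y$ is continuous, $X_\sigma=Y_\sigma$ on that event. Conditioning on $\sF_\sigma$ and shifting time, we may assume that $\sigma=0$ almost surely.

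Put $v:=b_0(x)$, and choose a neighbourhood $O$ of $(0,x)$ with $\sup_O|b-v|<\delta\kappa$, where $\delta$ is as in Theorem \ref{Stab}. Let $\tau>0$ be the first time at which $(t,X_t)$ or $(t,Y_t)$ leaves $O$. Up to time $\tau$, both processes solve the equation with drift $(b-v)1_O$ and noise $L_t+vt$. This noise has the same functions $q$ and $m$ as $L$. Theorem \ref{Stab} gives $X=Y$ up to time $\tau$, which contradicts $\sigma=0$. So pathwise uniqueness holds, and Lemma \ref{Comp} and the Yamada--Watanabe theorem give a strong solution.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main3}]
Since $\kappa=\infty$, Theorems \ref{Weak} and \ref{Stab} apply to every bounded measurable drift. This gives weak well-posedness and, with the Yamada--Watanabe theorem, part (a).

For (b), take $b$ from Theorem \ref{Counter}. The noise can be recovered from a solution through the equation. So uniqueness in law of $X$ implies uniqueness in law of the pair $(X,L)$. If some solution had the form $\Phi(L)$ with $\Phi$ measurable, then every solution would equal $\Phi(L)$ almost surely. This contradicts Theorem \ref{Counter}.
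\end{proof}

\begin{thebibliography}{99}

\bibitem{ABM} Athreya S., Butkovsky O. and Mytnik L.: Strong existence and uniqueness for stable stochastic differential equations with distributional drift. Ann. Probab., 48(2020), 178--210.

\bibitem{BF} Berg C. and Forst G.: Potential theory on locally compact abelian groups. Springer, 1975.

\bibitem{CMP} Chaudru de Raynal P.-E., Menozzi S. and Priola E.: Weak well-posedness of multidimensional stable driven SDEs in the critical case. arXiv:2001.04211.

\bibitem{CSZ} Chen Z.-Q., Song R. and Zhang X.: Stochastic flows for L\'evy processes with H\"older drifts. Rev. Mat. Iberoam., 34(2018), 1755--1788.

\bibitem{CZZ} Chen Z.-Q., Zhang X. and Zhao G.: Supercritical SDEs driven by multiplicative stable-like L\'evy processes. Trans. Amer. Math. Soc., 374(2021), 7621--7655.

\bibitem{CD} Crippa G. and De Lellis C.: Estimates and regularity results for the DiPerna--Lions flow. J. Reine Angew. Math., 616(2008), 15--46.

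\bibitem{DR} Dong H. and Ryu J.: $L_p$-estimates for nonlocal equations with general L\'evy measures. arXiv:2512.24704.

\bibitem{DS} Dunford N. and Schwartz J.T.: Linear operators, Part I. Interscience, 1958.

\bibitem{DRF} Duoandikoetxea J. and Rubio de Francia J.L.: Maximal and singular integral operators via Fourier transform estimates. Invent. Math., 84(1986), 541--561.

\bibitem{EK} Ethier S.N. and Kurtz T.G.: Markov processes: characterization and convergence. Wiley, 1986.

\bibitem{Gr} Grafakos L.: Classical Fourier analysis, 3rd ed. Springer, 2014.

\bibitem{HR} Hess-Childs E. and Rowan K.: Sharp pathwise nonuniqueness for additive SDEs. arXiv:2604.23883.

\bibitem{KP} Krylov N.V. and Priola E.: Poisson stochastic process and basic Schauder and Sobolev estimates in the theory of parabolic equations. Arch. Ration. Mech. Anal., 225(2017), 1089--1126.

\bibitem{KR} Krylov N.V. and R\"ockner M.: Strong solutions of stochastic equations with singular time dependent drift. Probab. Theory Relat. Fields, 131(2005), 154--196.

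\bibitem{Ku} Kurtz T.G.: Weak and strong solutions of general stochastic models. Electron. Commun. Probab., 19(2014), no. 58.

\bibitem{Na} Nadirashvili N.: Nonuniqueness in the martingale problem and the Dirichlet problem for uniformly elliptic operators. Ann. Scuola Norm. Sup. Pisa Cl. Sci., 24(1997), 537--550.

\bibitem{Pr} Priola E.: Pathwise uniqueness for singular SDEs driven by stable processes. Osaka J. Math., 49(2012), 421--447.

\bibitem{Sa} Safonov M.V.: Nonuniqueness for second-order elliptic equations with measurable coefficients. SIAM J. Math. Anal., 30(1999), 879--895.

\bibitem{SV} Stroock D.W. and Varadhan S.R.S.: Multidimensional diffusion processes. Springer, 1979.

\bibitem{TTW} Tanaka H., Tsuchiya M. and Watanabe S.: Perturbation of drift-type for L\'evy processes. J. Math. Kyoto Univ., 14(1974), 73--92.

\bibitem{Ve} Veretennikov A.Ju.: On the strong solutions of stochastic differential equations. Theory Probab. Appl., 24(1979), 354--366.

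\bibitem{Zh} Zhang X.: Discontinuous stochastic differential equations driven by L\'evy processes. arXiv:1011.5600.

\bibitem{Zv} Zvonkin A.K.: A transformation of the phase space of a diffusion process that removes the drift. Mat. Sbornik, 93(135)(1974), 129--149.

\end{thebibliography}
\end{document}
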